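# Cyclic amalgams of automatic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** An amalgam of two automatic groups over an infinite cyclic subgroup need not be automatic, or even quasi-isometric to an automatic group. One factor can be the fundamental group of the Klein bottle. The obstruction is a maximum principle for combing lines, applied next to a coset that the combing is forced to cross.

The class of automatic groups is closed under direct products, under passage to subgroups and supergroups of finite index, and under amalgams and HNN extensions over finite subgroups [E…, chapter 4, theorems 12.1.4 and 12.1.9]. The next edge group to consider is $\mathbf Z$. HNN extensions over $\mathbf Z$ can leave the class, as the Baumslag–Solitar groups show, because the stable letter may match elements of different lengths. In an amalgam one can correct for this by rescaling a factor, and an amalgam of CAT(0) groups over $\mathbf Z$ is always CAT(0) [BH, II.11.17].

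Baumslag, Gersten, Shapiro and Short proved that an amalgam over $\mathbf Z$ is automatic when both factors are abelian or both are word hyperbolic [BGSS, theorems B and D]. Shapiro [S] and Hermiller, Holt, Rees and Susse [HHRS] give further combination theorems, with hypotheses on how the edge group lies in the automatic structures of the factors. These results leave open whether every amalgam of two automatic groups over $\mathbf Z$ is automatic.

The answer is no, even when one factor is virtually abelian:

**Theorem A.** *There is a torsion free automatic group $B$, with an infinite cyclic retract $C=\langle c\rangle$, that has the following property. Let $A=\langle p,q\mid qpq^{-1}=p^{-1}\rangle$ be the Klein bottle group, and let $\Gamma=A*_CB$ be the amalgam identifying $pq^2$ with $c$. Then $\Gamma$ is not quasi-isometric to any automatic group.*

The Klein bottle can be traded for a torus, at the cost of a second edge:

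**Theorem B.** *There is a tree of three automatic groups, with infinite cyclic edge groups and middle vertex group $\mathbf Z^2$, whose fundamental group is not automatic.*

*Proof.* Map $\Gamma$ onto $\mathbf Z/2$ by killing $p$ and $B$. The kernel is obtained from $\langle p,q^2\rangle=\mathbf Z^2$ by attaching one copy of $B$ along $pq^2$ and another along $p^{-1}q^2$. It has index two in $\Gamma$, so theorem A applies. ◇

We do not decide whether an amalgam of two biautomatic groups over $\mathbf Z$ must be automatic.

## Proof of theorem A

Write $F(\cdot,\cdot)$ for a free group of rank two, and put
$$F=F(a_1,a_3)\times F(a_2,a_4),\qquad E=F(c,z),\qquad V=F\times E.$$
The elements
$$b_0=a_1,\qquad b_1=a_1^{-4}a_2,\qquad b_2=a_2^{-1}a_3,\qquad b_3=a_3^{-1}a_4$$
give a basis for the abelianization of $F$. Define the multiple HNN extension
$$B=\langle\, V,t_1,t_2,t_3\mid t_ib_0t_i^{-1}=b_i,\ \ t_ict_i^{-1}=c\quad(i=1,2,3)\,\rangle .$$
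It is torsion free, and killing every generator except $c$ retracts it onto $C$. Let $G<B$ be the subgroup generated by the $a_i$ and the $t_i$. Note that $G$ commutes with $c$.

In the next section we define a *flow* on a group, and show that every group quasi-isometric to an automatic group has one. Theorem A therefore reduces to two statements:

**Theorem C.** *The group $B$ is automatic.*

**Theorem D.** *The group $\Gamma$ has no flow.*

Here is an informal outline. In $F$, a segment $b_0^{4n}$ runs from the boundary to the middle of a quadrilateral whose boundary points can all be reached by three segments $b_1^{n_1},b_2^{n_2},b_3^{n_3}$ with $|n_i|\le n$. Since the $b_i$ are conjugate, this obstructs combing lines that stay in $G$. The combing of $B$ avoids the obstruction by making excursions in the $z$ direction. These excursions cannot slide along $c$, so the combing lines must finish by running along cosets of $C$. But in $A$ the cosets of $C$ point in two different directions, and a combing line cannot run along both.

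The quadrilateral comes from the relations in the Dicks–Leary presentations [DL]. Playing conjugate elements of a flat against each other goes back to Gersten [G].

## Review of automatic groups

Let $\mathcal A$ be a finite alphabet mapping to a generating set of a group, and write $\overline u$ for the value of a word $u$. A word determines a path starting at $1$, which stays at its endpoint once the word is exhausted. Two paths *$D$-fellow travel* if they are within distance $D$ at each time.

An *automatic structure* is a regular language $L\subset\mathcal A^*$ mapping onto the group, such that any two words of $L$ whose values are equal, or differ by a generator on the right, fellow travel with a uniform constant [E…, theorem 2.3.5]. The last condition may be checked on any finite generating set. Every automatic group has a structure with unique representatives [E…, theorem 2.5.1]. For such a structure, the length of the representative of $x$ is a Lipschitz function of $x$ [E…, lemma 2.3.9].

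A *flow* on a group with a word metric consists of a base point $o$, a function $\ell$ to the nonnegative integers, and self-maps $\Phi_0=\mathrm{id},\Phi_1,\Phi_2,\dots$, such that for some $K\ge1$:

1. $d(\Phi_tx,\Phi_{t+1}x)\le K$, and $\Phi_tx=o$ for $t\ge\ell(x)$;
2. $d(\Phi_tx,\Phi_ty)\le K\,d(x,y)$;
3. $d(\Phi_s\Phi_tx,\Phi_{s+t}x)\le K$;
4. $t\le K\,d(x,\Phi_tx)+K$ for $t\le\ell(x)$.

This is essentially a quasigeodesic combing that is coherent in the sense of [EW], read backwards.

**Flow Lemma.** *A group quasi-isometric to an automatic group has a flow.*

*Proof.* Conjugating a flow by a quasi-isometry gives a flow, after a bounded adjustment at time $0$. So consider an automatic structure with unique representatives $w(x)$. Let $\ell(x)$ be the length of $w(x)$, and let $\Phi_tx$ be the value of its prefix of length $\max(\ell(x)-t,0)$. Then (1) is clear. Property (2) follows from fellow travelling, since $\ell$ is Lipschitz.

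A prefix $u$ of an accepted word can be completed to an accepted word by boundedly many letters. Hence $w(\overline u)$ fellow travels with $u$, and their lengths differ by a bounded amount. This gives (3). It also gives $\ell(\Phi_tx)=\ell(x)-t+O(1)$ for $t\le\ell(x)$, which implies (4). ◇

**Covering Lemma (cf. [E…, theorem 10.2.1]).** *Let a group with a flow act freely and cocompactly on a contractible 3-dimensional cell complex $X$, and identify the group with an orbit. There is a constant $D$ such that, for every cellular 3-chain $Z$, each point in the support of $Z$ lies within $D$ of some $\Phi_tx$, where $t\le\ell(x)$ and $x$ lies within $D$ of the support of $\partial Z$.*

*Proof.* The complex $X$ is uniformly contractible. By induction on dimension, choose chain maps $\phi_t$ with $\phi_0=\mathrm{id}$, and chain homotopies $H_t$ from $\phi_t$ to $\phi_{t+1}$, which send each cell near $x$ to a chain uniformly near $\Phi_tx$.

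For large $t_0$, the cycle $\phi_{t_0}(\partial Z)$ lies near $o$, and so bounds a chain near $o$. Add to this chain the chains $H_t(\partial Z)$ for $t<t_0$, with suitable signs. The result has boundary $\partial Z$ and is supported where the lemma requires. It equals $Z$, because $X$ has no nonzero 3-cycles. ◇

## An automatic structure for $B$

Our normal forms push powers of $c$ to the right and powers of the $b_i$ to the left. The use of right transversals, and the attention to crossover between edge groups, follow [HHRS].

If $a$ is one of the six generators of $V$ and $v\in V$, let $\lambda_a(v)$ be the exponent of the longest power of $a$ that begins the reduced word of the corresponding coordinate of $v$. Put
$$\gamma_0=\lambda_{a_1},\quad \gamma_1=\tfrac12\big(\lambda_{a_2}-\tfrac14\lambda_{a_1}\big),\quad \gamma_2=\tfrac12(\lambda_{a_3}-\lambda_{a_2}),\quad \gamma_3=\tfrac12(\lambda_{a_4}-\lambda_{a_3}).$$
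Let $\varphi_i:V\to\mathbf Z$ be the homomorphism that kills $E$ and has $\varphi_i(b_j)=\delta_{ij}$. Define
$$\Pi_i=\tfrac78\varphi_i+\tfrac18\gamma_i+\lambda_z,\qquad T_i=\{v\in V\mid 0\le\Pi_i(v)<1\}.$$
The function $\Pi_i$ is Lipschitz, takes values in $\frac1{64}\mathbf Z$, and satisfies $\Pi_i(vc)=\Pi_i(v)$ and $\Pi_i(b_iv)=\Pi_i(v)+1$. So each $v\in V$ is uniquely $b_i^mv'$ with $v'\in T_i$, and $m=\lfloor\Pi_i(v)\rfloor$.

**Crossover Lemma.** *Given $v\in V$ and indices $i,l$, there is a number $\theta$ such that $\Pi_i(vb_l^k)=\Pi_i(v)+\theta k$ for all $k$. If $l=i$ and $v$ commutes with $b_i$, then $\theta=1$. Otherwise $|\theta|\le15/16$.*

*Proof.* Let $a,a'$ be generators of a free group and $x$ an element. The function $k\mapsto\lambda_a(xa'^k)$ is constant, unless $a'=a$ and $x\in\langle a\rangle$, when it is $\lambda_a(x)+k$. Each coordinate of $b_l$ is a power of a generator. Hence $k\mapsto\gamma_i(vb_l^k)$ is affine, with slope at most $4$ in absolute value.

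If $l\ne i$, this gives $|\theta|\le1/2$. If $l=i$, the slope is $1$ when $v$ commutes with $b_i$, and is $0$ or $1/2$ otherwise. ◇

We now spell each $v=(x,y)\in T_i$ by a word $w_i(v)$. Write $x$ as a reduced word in $a_1,a_3$ followed by a reduced word in $a_2,a_4$. For each prefix $x'$ there is exactly one $m$ with $(x',z^m)\in T_i$, and successive values of $m$ differ boundedly. These points form a path from $1$ to $(x,z^{\lambda_z(y)})$, spelled with finitely many letters of the form $a_j^{\pm1}z^n$. Follow it by the rest of the reduced word for $y$.

The resulting word $w_i(v)$ has length $|x|+|y|-|\lambda_z(y)|$. These words form a regular language. An automaton need only remember the last letter, the fractional part of $\Pi_i$, and whether each coordinate read so far is a power of a generator.

For arbitrary $v=(x,y)\in V$, let $w_*(v)$ be the word for $x$ followed by the reduced word for $y$, with no inserted powers of $z$.

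**Piece Lemma.** *For each $D$ there is $D'$ with the following property. Suppose $v,v'\in T_i$, $|m|\le D$, and $v^{-1}b_i^mv'$ has length at most $D$ in $V$. Then the path $w_i(v)$ starting at $1$ and the path $w_i(v')$ starting at $b_i^m$ are $D'$-fellow travellers, and their lengths differ by at most $D'$. The same holds for $w_*$, with $m=0$.*

*Proof.* Geodesics in a tree with nearby endpoints fellow travel and have nearly equal lengths. This proves the statement for $w_*$, and also for the $F$-coordinates of the two paths.

While the $F$-coordinates are moving, the $E$-coordinates are powers of $z$. They are determined by the conditions $\Pi_i\in[0,1)$ on the first path and $\Pi_i\in[m,m+1)$ on the second. They stay close because $\Pi_i$ is Lipschitz. After that, both paths follow geodesics in $E$ with nearby endpoints. ◇

For a stable letter $s=t_j^{\pm1}$, define indices $s^-,s^+$ by $b_{s^-}s=s\,b_{s^+}$. Set $P=176$ and $R=181$. For $|k|\le R$, the *crossing* $X(k,s)$ is the word consisting of $P|k|$ copies of a letter representing $1$, followed by one new letter representing $b_{s^-}^ks$.

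Let $L_0$ be the set of words
$$u=w_*(v_0)\,X(k_1,s_1)\,w_{s_1^+}(v_1)\cdots X(k_n,s_n)\,w_{s_n^+}(v_n),$$
where $v_0\in V$ and $v_j\in T_{s_j^+}$ for $j\ge1$, subject to three conditions:

- (a) for $j<n$, the $E$-coordinate of $v_j$ does not end in $c^{\pm1}$;
- (b) if $s_{j+1}=s_j^{-1}$, then $v_j\ne1$;
- (c) $k_{j+1}=0$ if $v_j$ is *parallel*, meaning that $j\ge1$, $s_{j+1}^-=s_j^+$, and $v_j$ commutes with $b_{s_j^+}$.

The language $L_0$ is regular. Define $g_j$ so that $g_js_j$ is the value of the prefix ending with the $j$th crossing, and put $W_j=g_j\langle b_{s_j^-}\rangle$.

**Wall Lemma.** *Every element of $B$ is represented in $L_0$. The sequence $(W_1,s_1),\dots,(W_n,s_n)$ depends only on the coset $\overline uV$.*

*Proof.* Start with an expression for the given element that is reduced in Britton's sense. Working from left to right, move terminal powers of $c$ across the stable letters. Then, working from right to left, move powers of the $b_i$ leftwards until each $v_j$ with $j\ge1$ lies in its transversal. The second operation leaves the $E$-coordinates unchanged, so we obtain a word of $L_0$ with all $k_j=0$.

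By (a) and (b), every word of $L_0$ is reduced in Britton's sense. So $\overline uV$ determines the letters $s_j$ and the cosets $g_j\langle b_{s_j^-},c\rangle$. By induction on $j$, the $E$-coordinates of $v_{j-1}$ in two such words differ on the right by a power of $c$. By (a) they are equal, and so $W_j$ is determined. ◇

Call a pair $(W,s)$ a *wall* if it occurs as $(W_n,s_n)$ for some word of $L_0$. The wall determines $v_{n-1}$ up to multiplication by powers of $b_{s_{n-1}^+}$ on the left (if $n>1$) and of $b_{s^-}$ on the right. In particular it determines whether $v_{n-1}$ is parallel, and in that case we call the wall parallel.

Let $g\in W$, $b=b_{s^-}$ and $v\in T_{s^+}$. By the *Wall Lemma*, the words of $L_0$ representing $gsv$ are exactly the words
$$u\,X(k,s)\,w_{s^+}(v),\tag{1}$$
where $u\in L_0$ represents $gb^{-k}$, $|k|\le R$, and $k=0$ if the wall is parallel.

Let $\ell(g)$ be the least length of a word of $L_0$ representing $g$. Let $L\subset L_0$ consist of the words that attain this least length. We show in three steps that $L$ is an automatic structure.

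## Step 1: lengths along a wall

We claim that for every wall $(W,s)$, with $b=b_{s^-}$,
$$|\ell(gbs)-\ell(gs)|\le P\qquad(g\in W),\tag{2}$$
and that for a wall which is not parallel,
$$|\ell(gb^k)-\ell(g)|\le(P-1)|k|+R\qquad(g\in W,\ k\in\mathbf Z).\tag{3}$$

Use induction on the position $n$ of the wall. If $n=1$, then (3) holds because $b$ has length at most $5$ in $V$.

If $n>1$, let $(W',s')$ be the preceding wall and put $i=s'^+$. Write $g=g's'v$ with $g'\in W'$ and $v\in T_i$. Then
$$vb^k=b_i^mv_k,\qquad v_k\in T_i,\qquad m=\lfloor\Pi_i(v)+\theta k\rfloor.$$
By (1), $\ell(gb^k)$ is the sum of $\ell(g'b_{s'^-}^ms')$ and the length of $w_i(v_k)$.

If the wall is parallel, then $m=k$, $v_k=v$, and $\ell(gb^ks)=\ell(gb^k)+1$. So (2) follows by induction.

Otherwise the *Crossover Lemma* gives $|m|\le\frac{15}{16}|k|+1$. The lengths of $w_i(v_k)$ and $w_i(v)$ differ by at most $5|m|+5|k|\le10|k|+5$. By induction,
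$$|\ell(gb^k)-\ell(g)|\le P\big(\tfrac{15}{16}|k|+1\big)+10|k|+5=(P-1)|k|+R,$$
which is (3).

It remains to deduce (2) from (3). By (1),
$$\ell(gs)=1+\min_{|k|\le R}\big(\ell(gb^{-k})+P|k|\big).$$
By (3), a term with $|k|>R$ would exceed the term with $k=0$. The minimum may therefore be taken over all $k\in\mathbf Z$, and (2) follows.

## Step 2: the fellow traveller property for $L$

Call $u\in L_0$ *$D$-efficient* if each prefix ending with a crossing has length at most $D$ more than the $\ell$-value of the element it represents. By (1), $L$ is exactly the set of $0$-efficient words.

**Efficiency Lemma.** *For each $D$ there is $D'$ such that any two $D$-efficient words, whose values differ on the right by an element of $V$ of length at most $D$, are $D'$-fellow travellers.*

*Proof.* The two words $u,u'$ have the same walls, so $g_j'=g_jb_{s_j^-}^{m_j}$ for some integers $m_j$. The last integer $m_n$ is bounded in terms of $D$, because the functions $\Pi_i$ are Lipschitz. For $1\le j<n$ we have
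$$v_j\,b_{s_{j+1}^-}^{\,m_{j+1}+k_{j+1}-k'_{j+1}}=b_{s_j^+}^{\,m_j}\,v_j'.$$
If $v_j$ is parallel, then $m_j=m_{j+1}$ by (c). Otherwise the *Crossover Lemma* gives
$$|m_j|\le\tfrac{15}{16}\big(|m_{j+1}|+2R\big)+1.$$
Thus $|m_j|\le\max(|m_n|,\,30R+16)$ for every $j$.

By (2), the times at which $u$ and $u'$ finish the $j$th crossing differ by at most $P|m_j|+D$. Corresponding pieces fellow travel by the *Piece Lemma*, and crossings have bounded length. Hence the whole words fellow travel. ◇

This handles words of $L$ whose values are equal or differ by a generator of $V$. Now suppose $u,u'\in L$ and $\overline{u'}=\overline us$ for a stable letter $s$. After exchanging the two words if necessary, assume that $u'$ has one more crossing than $u$.

Write $\overline u=gc^n$, where the $E$-coordinate of the last piece of $g$ does not end in $c^{\pm1}$. Then $\overline{u'}=gsc^n$ and $c^n\in T_{s^+}$. By (1), $u'=u''X(k,s)c^n$, where $u''$ represents $gb_{s^-}^{-k}$.

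The word $u''c^n$ lies in $L_0$, is $0$-efficient, and represents $\overline ub_{s^-}^{-k}$. So it fellow travels with $u$. It also fellow travels with $u'$, because $X(k,s)$ has bounded length and its value commutes with $c$.

## Step 3: regularity of $L$

We use falsification by a fellow traveller, as in [NS]. Let $u\in L_0-L$, and let $u_1=u_2X(k,s)$ be the shortest prefix of $u$ that ends with a crossing and is not in $L$. Then $u_2\in L$, and the last wall of $u_1$ is not parallel.

By (1) and (3), the word $u_1$ is $D$-efficient for a constant $D$ depending only on $P$ and $R$. By the *Efficiency Lemma*, $u_1$ is a $D'$-fellow traveller of a shorter word of $L_0$ with the same value.

Let $N$ be the set of words of $L_0$ that end with a crossing and $D'$-fellow travel with a shorter word of $L_0$ having the same value. An automaton can guess the shorter word and track the word difference, so $N$ is regular. No word of $L$ has a prefix in $N$, and we have just seen that every word of $L_0-L$ has one. Hence $L=L_0-N\mathcal A^*$ is regular, where $\mathcal A$ is the alphabet of $L_0$. This proves theorem C. ◇

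## The group $\Gamma$ has no flow

Generate $\Gamma$ by $p,q$ and the given generators of $B$, and suppose that $\Phi$ is a flow with constant $K$. We need three pieces of structure.

First, $\Gamma$ has a finite 3-dimensional classifying space. Start with the product of three roses for $V$, attach a copy of $T^2\times[0,1]$ for each $t_i$, and join on a Klein bottle by an annulus. So the *Covering Lemma* applies to the universal cover $X$.

Second, there are homomorphisms $h,\omega:\Gamma\to\mathbf Z$ defined by
$$h(q)=1,\quad h(c)=2,\qquad \omega(a_1)=1,\quad\omega(a_2)=5,\quad\omega(a_3)=6,\quad\omega(a_4)=7,$$
each vanishing on the remaining generators. Note that $\omega(b_i)=1$ for all $i$.

Third, let $A$ act on $\mathbf R^2$ by $p(\xi,\eta)=(\xi+1,\eta)$ and $q(\xi,\eta)=(-\xi,\eta+1)$. For $g\in A$ put $\rho(g)=g(0)$; its second coordinate is $h(g)$. The image of a coset $W=gC\subset A$ lies on a line of direction $(1,2)$ or $(-1,2)$, according to the parity of $h(g)$.

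The Bass–Serre tree divides $\Gamma-A$ into *branches*, one for each such coset $W$. The branch at $W=gC$ contains $gB-W$, and every edge of the Cayley graph leaving the branch ends in $W$. For $x$ in this branch, let $\rho(x)$ be the point of height $h(x)$ on the line through $\rho(W)$. Then $\rho:\Gamma\to\mathbf R^2$ is Lipschitz, and its restriction to $A$ is a quasi-isometry.

The proof of theorem D takes three steps. We find a large region of $A$ where the flow is nearly a translation. We then measure the time needed to flow out of a branch attached there. Finally we show that this time function cannot be Lipschitz.

## Step 1: a region of translation

**Translation Lemma.** *There are a vector $\nu\ne0$ in $\mathbf R^2$ and a sequence of pairs $(g,r)$, with $g\in A$ and $r\to\infty$, such that*
$$\rho(\Phi_tx)=\rho(x)+t\nu+o(r)$$
*uniformly for $x\in A$ with $d(x,g)\le r$ and for $0\le t\le r$.*

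*Proof.* Let $\alpha:[0,1]\to\mathbf R^2$ run once around the unit circle at constant speed. Choose $x_n(s)\in A$ with $\rho(x_n(s))$ at bounded distance from $n\alpha(s)$. By axiom (4) there is a constant $t_0$ with $\ell(x_n(s))\le\lfloor nt_0\rfloor$ for all large $n$. On the rectangle $[0,1]\times[0,t_0]$ put
$$y_n(s,t)=\Phi_{\lfloor nt\rfloor}x_n(s).$$
The functions $\rho(y_n)/n$ and $d(y_n,A)/n$ are uniformly Lipschitz up to errors $O(1/n)$. Along a subsequence they converge uniformly to Lipschitz functions $\phi$ and $\delta$.

The map $\phi$ is a null-homotopy of $\alpha$, so its image contains the unit disc. By Rademacher's theorem and the area formula [F, 3.1.6 and 3.2.3], the set $S$ of points where $\phi$ has an invertible derivative has positive measure.

Suppose $\delta(\zeta)>0$. For large $n$, the map $y_n$ sends a fixed small neighbourhood of $\zeta$ to a coarsely connected set far from $A$, and hence into a single branch. So $\phi$ sends that neighbourhood into a line, and $\zeta\notin S$. Thus $\delta$ vanishes on $S$.

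Choose $\zeta\in S$ in the interior of the rectangle, at which $\delta$ is differentiable. Since $\delta\ge0$, its derivative at $\zeta$ is zero. Put $\nu=\partial_t\phi(\zeta)$, which is nonzero.

Given $\varepsilon>0$, take $\kappa>0$ small and then $n$ large. Put $r=\lfloor\kappa n\rfloor$, and choose $g\in A$ with $\rho(g)$ at bounded distance from $n\phi(\zeta)$. For $x\in A$ with $d(x,g)\le r$, solve
$$\phi(\zeta)+d\phi_\zeta(\zeta'-\zeta)=\rho(x)/n.$$
Then $|\zeta'-\zeta|=O(\kappa)$. By differentiability, $y_n(\zeta')$ is within $O(\varepsilon r)$ of $A$, and its image under $\rho$ is within $O(\varepsilon r)$ of $\rho(x)$. Hence $d(x,y_n(\zeta'))=O(\varepsilon r)$.

By axioms (2) and (3), for $t\le r$ the point $\Phi_tx$ is within $O(\varepsilon r)$ of $y_n(\zeta'+(0,t/n))$. The image of the latter under $\rho$ is $\rho(x)+t\nu+O(\varepsilon r)$. The implied constants do not depend on $\varepsilon$, so we may let $\varepsilon\to0$. ◇

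At least one of the directions $(\pm1,2)$ is not parallel to $\nu$. Replacing $g$ by $gq$ and $r$ by $r-1$ where necessary, we may assume that $W=gC$ has this direction throughout the sequence. This is the reason for using the Klein bottle. From now on, all error terms $o(r)$ refer to this sequence and are uniform.

## Step 2: the time needed to leave a branch

Let $U$ be the union of $W$ and its branch. Let $\mu$ be the linear functional on $\mathbf R^2$ that vanishes on the direction of $W$ and has $\mu(\nu)=1$. Put
$$\lambda(x)=\mu\big(\rho(x)-\rho(g)\big),\qquad r_0=\lfloor r/2\rfloor,\qquad \tau(x)=r_0-\lambda(\Phi_{r_0}x).$$
Then $\lambda$ vanishes on $U$. Choose $K_1\ge1$, independent of $(g,r)$, so that every function $\lambda\circ\Phi_t$ is $K_1$-Lipschitz. In particular $\tau$ is $K_1$-Lipschitz. Set
$$r_1=\Big\lfloor\frac{r}{100KK_1}\Big\rfloor,\qquad r_2=\frac{r_1}{2KK_1}.$$

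**Time Lemma.** *Let $x\in U$ with $d(x,g)\le2r_1$. Then*

- (i) $\tau(x)\ge d(x,W)/K-o(r)$, *and* $\tau(x)=o(r)$ *if* $x\in W$;
- (ii) $\tau(\Phi_tx)=\tau(x)-t+o(r)$ *for* $0\le t\le r_0$.

*Proof.* For $t\le r$, the *Translation Lemma* gives
$$\lambda(\Phi_tx)\ge\lambda(\Phi_tg)-2K_1r_1=t-2K_1r_1-o(r).$$
So $\Phi_tx$ has left $U$ by time $3K_1r_1$. At some time $t_1\le3K_1r_1$ it is therefore within $K$ of a point $x_1\in W$. If $x\in W$, take $t_1=0$ and $x_1=x$.

We have $d(x_1,g)\le r$, so the *Translation Lemma* applies to $x_1$. Together with axioms (2) and (3), it gives
$$\lambda(\Phi_tx)=t-t_1+o(r)\qquad(t_1\le t\le r).$$
Taking $t=r_0$ yields $\tau(x)=t_1+o(r)$, which proves (i). Evaluating the same formula at time $r_0+t$ and using axiom (3) proves (ii). ◇

Define
$$\sigma(x)=\tau(x)-\frac{|h(x)-h(g)|}{2K}.$$
One step of the flow changes $h$ by at most $2K$. So under the hypotheses of (ii),
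$$\sigma(\Phi_tx)\le\sigma(x)+o(r).\tag{4}$$

For $x\in G$, write $|x|$ for its length in the generators $a_i,t_i$, and put
$$f(x)=\max_{|k|\le r_1}\sigma(gxc^k)=\max_{|k|\le r_1}\big(\tau(gxc^k)-|k|/K\big).$$
Since $G$ commutes with $c$, the function $f$ is $K_1$-Lipschitz on $G$. The homomorphism $\omega$ is $7$-Lipschitz and constant on $W$, so (i) gives
$$f(1)=o(r),\qquad f(x)\ge\frac{|\omega(x)|}{7K}-o(r)\quad\text{for }|x|\le r_1.\tag{5}$$

**Maximum Lemma.** *If $x\in G$ and $|x|+4|n|+10\le r_2$, then*
$$f(x)\le\max_{|n_1|,|n_2|,|n_3|\le|n|}f\big(x\,a_1^{4n}\,b_1^{n_1}b_2^{n_2}b_3^{n_3}\big)+o(r).$$

*Proof.* The case $n=0$ is trivial. Assume $n>0$; for $n<0$, invert all the $a_i$ and $b_i$ in what follows.

The group $F$ is the vertex set of a product of two trees. In the first tree take the line formed by the nonnegative powers of $a_1$ and $a_3$. In the second take the line formed by the nonnegative powers of $a_2$ and $a_4$. Their product is a plane, and in it the points $a_1^{4n},a_2^n,a_3^n,a_4^n$ span a quadrilateral with $1$ in its interior. The four sides are traced out, as $0\le j\le n$, by
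$$a_1^{4n}b_1^j,\qquad a_1^{4n}b_1^nb_2^j,\qquad a_1^{4n}b_1^nb_2^nb_3^j,\qquad a_1^{4n}b_1^jb_2^jb_3^j=a_1^{4(n-j)}a_4^j.$$

Let $Q$ be the union of the unit squares meeting this quadrilateral. Let $Z$ be the 3-chain in $X$ obtained by multiplying $Q$ by the segment from $c^{-r_1}$ to $c^{r_1}$ and translating by $gx$. Its vertices lie in $U$, within $2r_1$ of $g$.

Choose $k$ with $f(x)=\sigma(gxc^k)$. By the *Covering Lemma* and axiom (2), the point $gxc^k$ is at bounded distance from $\Phi_ty$ for some vertex $y=gxuc^j$ of $\partial Z$. By axiom (4) we may take $t\le4Kr_1+O(1)\le r_0$. Inequality (4) now gives
$$f(x)\le\sigma(y)+o(r).$$

If $|j|=r_1$, then
$$\sigma(y)\le\tau(gc^j)+K_1r_2-\frac{r_1}{K}=-\frac{r_1}{2K}+o(r).$$
For large $r$ this is impossible, because $f(x)\ge-o(r)$ by (5). So $u$ lies on $\partial Q$, at bounded distance from one of the points listed above. Since $\sigma(y)\le f(xu)$ and $f$ is Lipschitz, the lemma follows. ◇

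## Step 3: the contradiction

Fix $J$ with $(4/3)^J>7KK_1$, and put $N=\lfloor r_2/(50J4^J)\rfloor$. Thus $N$ grows like a fixed positive multiple of $r$. For $0\le j\le J$ define
$$M_j=\max\big\{\,|f(xb_0^n)-f(x)|\ :\ |n|\le4^jN,\ \ |x|\le20(J-j)4^JN\,\big\}.$$
We claim that
$$M_{j+1}\le3M_j+o(r)\qquad(0\le j<J).$$

Take a pair $x,xb_0^n$ realizing $M_{j+1}$, and let $x'$ be the member with the larger value of $f$. The other member is within distance $3$ of $x'a_1^{4n'}$ for some $|n'|\le4^jN$. By the *Maximum Lemma*, there are $|n_i|\le4^jN$ with
$$f(x')\le f\big(x'a_1^{4n'}b_1^{n_1}b_2^{n_2}b_3^{n_3}\big)+o(r).$$
Now $yb_i^{n_i}=(yt_i)\,b_0^{n_i}\,t_i^{-1}$. So each of the three factors $b_i^{n_i}$ changes $f$ by at most $M_j+2K_1$; the starting points $yt_i$ lie in the ball allowed for $M_j$. Hence $f(x')\le f(x'a_1^{4n'})+3M_j+o(r)$, which proves the claim.

Since $f$ is $K_1$-Lipschitz, $M_0\le K_1N$, and so $M_J\le3^JK_1N+o(r)$. On the other hand, applying (5) to $b_0^{4^JN}$ gives
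$$M_J\ge\frac{4^JN}{7K}-o(r).$$
For large $r$ these two bounds contradict the choice of $J$. This proves theorem D, and with it theorem A. ◇
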